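\documentclass{amsart}
\usepackage[margin=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Conformal bounds for widths with prescribed topology]{Conformal upper bounds for min-max widths with prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Simon--Smith width of a Riemannian three-sphere of unit volume is bounded by a constant which depends only on the conformal class. In particular, the same bound holds for the least area of an embedded minimal two-sphere. The result comes from a general property of closed manifolds of dimension $n\geq3$. Every metric of unit volume in a given conformal class can be pulled back by a diffeomorphism, isotopic to the identity, so that the volume of every smooth $k$-dimensional patch, $2\leq k\leq n-1$, is bounded in terms of a fixed number of its derivatives. We also obtain conformal upper bounds for the area of branched minimal two-spheres in any dimension, and for the level sets of Morse functions in a given isotopy class.
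\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Let $g$ be a Riemannian metric on the unit sphere $S^3\subset\R^4$, and let $\Sigma_t=S^3\cap\{x_4=t\}$, $-1\leq t\leq1$. We study the {\it Simon--Smith width}
\begin{equation}\label{width}
W(g):=\inf_{\{\Phi_t\}}\ \max_{-1\leq t\leq1}|\Phi_t(\Sigma_t)|_g .
\end{equation}
The infimum is taken over all smooth families of diffeomorphisms isotopic to the identity, and $|\cdot|_g$ stands for the Riemannian measure of the appropriate dimension.

By a theorem of Simon and Smith \cite{smith} (see also \cite{cdl,dlp}), $W(g)$ is positive and is a finite sum of areas of embedded minimal two-spheres, with repetitions allowed. An upper bound for $W(g)$ therefore produces a minimal surface of controlled area and of known topology. Marques and Neves \cite{mn} proved that $W(g)\leq4\pi$ if the Ricci curvature is positive and the scalar curvature is at least $6$.

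Our concern is with bounds which involve the volume and the conformal class, and no curvature. The model is the inequality of Korevaar \cite{korevaar} for the eigenvalues of the Laplacian on a closed $n$-dimensional manifold,
\begin{equation}\label{kor}
\lambda_j(g)\,|M|_g^{\frac2n}\leq C([g])\,j^{\frac2n},
\end{equation}
where $[g]$ is the conformal class of $g$ (see also \cite{gny,hass}). Its counterpart is known for the Almgren--Pitts width $W_{AP}$, which is defined through sweepouts by cycles of arbitrary topology. After the work of Guth \cite{guth} on Euclidean domains, Glynn-Adey and Liokumovich \cite{gl} proved that
\begin{equation}\label{ap}
W_{AP}(M,g)\leq C([g])\,|M|_g^{\frac{n-1}{n}} .
\end{equation}
A bound of this form under non-negative Ricci curvature was obtained independently by Sabourau \cite{sabourau}, and Wang \cite{wang} extended \eqref{ap} to the whole volume spectrum. The sweepouts in \cite{gl,sabourau,wang} are built by subdividing the manifold many times, and the topology of their slices is not controlled. They give no upper bound for \eqref{width}.

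Ambrozio and Montezuma \cite{am} asked how large $W(g)$ can be among the metrics of given volume in a conformal class. They proved the sharp inequality
\begin{equation}\label{amineq}
W(g)\leq\left(\frac{16}{\pi}\right)^{\frac13}|S^3|_g^{\frac23}
\end{equation}
for metrics which are conformal to the round one and have positive Ricci curvature. They also showed that $W(g)|S^3|_g^{-2/3}$ is unbounded on Berger spheres, so that a general bound has to depend on the conformal class. To our knowledge, it has remained open whether this ratio is bounded on a conformal class, even on the round one. We prove that it always is.

\begin{thm}\label{main}
For every Riemannian metric $g_0$ on $S^3$ there exists a constant $C>0$ such that
\begin{equation}\label{main_ineq}
W(g)\leq C\,|S^3|_g^{\frac23}
\end{equation}
for all $g\in[g_0]$. In particular, $(S^3,g)$ contains an embedded minimal two-sphere of area at most $C|S^3|_g^{2/3}$.
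\end{thm}

Theorem \ref{main} is a special case of a result which holds in every dimension and does not refer to a particular min-max problem. Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq3$, isometrically embedded in some $\R^q$. Let $Q^k=[0,1]^k$. For $f\in C^m(Q^k,M)$ and a metric $g$ on $M$ we set
$$
\|f\|_m:=\max_{1\leq|\alpha|\leq m}\ \sup_{Q^k}|\partial^\alpha f|,\qquad |f|_g:=\int_{Q^k}\sqrt{\det(f^*g)} .
$$
Thus $|f|_g$ is the $k$-dimensional volume of the image, counted with multiplicity. We use the same symbol when the domain is a compact $k$-dimensional manifold. The map $f$ need not be an immersion.

\begin{thm}\label{main_2}
For every $n\geq3$ there exists an integer $m=m(n)$ with the following property. For every $(M,g_0)$ as above there exists $C>0$ such that each $g\in[g_0]$ admits a smooth diffeomorphism $\Phi$ of $M$, isotopic to the identity, for which
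\begin{equation}\label{main_ineq_2}
|\Phi\circ f|_g\leq C\,(1+\|f\|_m)^k\,|M|_g^{\frac kn}
\end{equation}
for all $2\leq k\leq n-1$ and all $f\in C^m(Q^k,M)$.
\end{thm}

The diffeomorphism depends on $g$, but not on $k$ or $f$. The inequality is false without $\Phi$, and it is false for $k=1$ (see Remark \ref{curves}). Since one diffeomorphism serves for all maps, it can be applied to a whole sweepout, and it preserves the topology and the embeddedness of the slices.

\begin{cor}\label{cor1}
Let $\Sigma$ be a compact manifold of dimension $k$, $2\leq k\leq n-1$, and let $\mathcal F$ be a bounded subset of $C^m(\Sigma,M)$, with $m=m(n)$. There exists $C>0$, depending only on $(M,g_0)$ and $\mathcal F$, such that for all $g\in[g_0]$ the diffeomorphism $\Phi$ of Theorem \ref{main_2} satisfies
$$
\sup_{F\in\mathcal F}|\Phi\circ F|_g\leq C\,|M|_g^{\frac kn}.
$$
\end{cor}

For example, Corollary \ref{cor1} bounds the width of every Heegaard splitting of a closed three-manifold. It also applies to the four-parameter family of all round spheres in $S^3$, which is used in \cite{wz}. In higher codimension it has the following consequence.

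\begin{cor}\label{cor2}
Assume that $\pi_l(M)\neq0$ for some $l\geq2$. There exists $C>0$ such that, for all $g\in[g_0]$, the manifold $(M,g)$ contains a non-constant branched minimal two-sphere of area at most $C|M|_g^{2/n}$.
\end{cor}

We can also realize \eqref{ap} by a Morse function of prescribed type. In particular, the number of its critical points does not depend on the metric.

\begin{cor}\label{cor3}
Let $v$ be a Morse function on $M$. There exists $C>0$ such that, for all $g\in[g_0]$, every level set of $v\circ\Phi^{-1}$ has $(n-1)$-dimensional $g$-volume at most $C|M|_g^{(n-1)/n}$, where $\Phi$ is the diffeomorphism of Theorem \ref{main_2}.
\end{cor}

We do not determine the best constants. In particular, we do not decide whether \eqref{amineq} holds on the whole round conformal class.

As in \cite{korevaar,gny,gl}, we write $g=\rho^2g_0$ and regard $\rho^n\,dv_{g_0}$ as an arbitrary measure on the fixed space $(M,g_0)$. The diffeomorphism $\Phi$ approximates a composition of two maps. The first map spreads this measure. It magnifies the balls where the measure concentrates, and it pays for the long necks around them by collapsing most of each neck to a segment. The collapse costs no $k$-volume when $k\geq2$; maps which contract areas by pinching onto a curve appear in the work of Guth \cite{guth_thesis}. The balls are selected as in the concentration-compactness method of Lions \cite{lions}. The second map is a random perturbation of the identity at all dyadic scales, after which no patch with $m$ bounded derivatives can follow the set where the conformal factor is large. We analyze it by combining a martingale, a large deviation estimate and a net of patches. This scheme is due to Peres and Rams \cite{pr} and to Shmerkin and Suomala \cite{ss}, who used it for slices of random fractal measures.

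Section \ref{pre} contains the notation and two elementary lemmas. The two maps are constructed in Sections \ref{spread} and \ref{random}. Theorems \ref{main} and \ref{main_2} and Corollary \ref{cor1} are proved in Section \ref{proofs}, and Corollaries \ref{cor2} and \ref{cor3} in Appendix \ref{appendix}.

\section{Preliminaries and notation}\label{pre}

On $M$, open balls $B(x,r)$, integrals and norms of differentials refer to $g_0$. We write $C_n$ for positive constants depending only on $n$. We write $C$ for positive constants which may also depend on $(M,g_0)$, on its embedding and on the parameters $m,\beta,\varepsilon$ appearing below, but never on the conformal factor. Their values may change from line to line.

Let $\Diff_0(M)$ be the group of smooth diffeomorphisms isotopic to the identity, and let $\mathcal D$ be its closure in $C^1(M,M)$. The set $\mathcal D$ is closed under composition.

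Let $H$ be a $C^1$ map from $M$ to itself, or from $\R^n$ to itself, and let $s_1\geq\dots\geq s_n$ be the singular values of $dH$. For a continuous function $\rho\geq0$ we define the continuous functions
\begin{equation}\label{pullback}
\dil H:=\|\Lambda^2dH\|^{\frac12}=\sqrt{s_1s_2},\qquad H^\#\rho:=(\rho\circ H)\dil H .
\end{equation}
By the chain rule,
\begin{equation}\label{chain}
(H\circ H')^\#\rho\leq (H')^\#(H^\#\rho).
\end{equation}
If $k\geq2$, then $s_1\cdots s_k\leq s_1s_2^{k-1}\leq(\dil H)^k$. Hence, for $g=\rho^2g_0$ and $f\in C^1(Q^k,M)$,
\begin{equation}\label{volume}
|H\circ f|_g\leq\int_{Q^k}\big((H^\#\rho)\circ f\big)^k\,J_f,\qquad\text{where } J_f:=|\partial_1f\wedge\dots\wedge\partial_kf| .
\end{equation}
This is the only place where the assumption $k\geq2$ is used.

For fixed $m\geq2$ we let
$$
\mathcal S_k:=\{f\in C^m(Q^k,M):\|f\|_m\leq1\}.
$$
To each $f\in\mathcal S_k$ we associate the measure $\nu_f$ on $\R^q$ given by $\int w\,d\nu_f=\int_{Q^k}(w\circ f)J_f$. Its total mass is at most $1$. The next lemma consists of weak forms of estimates of Yomdin \cite{yomdin} and of Kolmogorov and Tikhomirov \cite{kt}.

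\begin{lem}\label{patches}
Let $0<r\leq1$ and $0<\zeta\leq1$.
\begin{enumerate}[i)]
\item For every $f\in\mathcal S_k$ and every ball $B\subset\R^q$ of radius $r$, we have $\nu_f(B)\leq Cr^{k-\frac{k^2}{m-1}}$.
\item There is a finite set $\mathcal N\subset\mathcal S_k$ with $\log\#\mathcal N\leq C\zeta^{-\frac k{m-1}}\log(2/\zeta)$ and with the following property. For each $f\in\mathcal S_k$ there is $f'\in\mathcal N$ such that
$$
\left|\int w\,d\nu_f-\int w\,d\nu_{f'}\right|\leq C\zeta\,(\sup|w|+\Lip w)
$$
for all bounded Lipschitz functions $w$ on $\R^q$.
\end{enumerate}
\end{lem}

\begin{proof}
Divide $Q^k$ into cubes of side $h$, where $1/h$ is an integer. On each of them, the Taylor polynomial $P$ of $f$ of order $m-1$ at the center satisfies
\begin{equation}\label{taylor}
|f-P|+|df-dP|\leq Ch^{m-1}.
\end{equation}

For $i)$ we take $1/h=\lceil r^{-k/(m-1)}\rceil$, so that $h^{m-1}\leq r^k\leq r$. On each small cube we have $J_f\leq J_P+Cr^k$ and $f^{-1}(B)\subset P^{-1}(B')$, where $B'$ is a ball of radius $Cr$. Moreover $J_P\leq\sum_I|\det dP_I|$, where $P_I$ runs over the projections of $P$ to the coordinate $k$-planes. By B\'ezout's theorem an equation $P_I=y$ has at most $(m-1)^k$ non-degenerate solutions, so the area formula gives $\int_{P^{-1}(B')}J_P\leq Cr^k$. Summing over the cubes we get $\nu_f(B)\leq Ch^{-k}r^k$, which is $i)$.

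For $ii)$ we take $1/h=\lceil\zeta^{-1/(m-1)}\rceil$. At the center of each small cube, round the components of $\partial^\alpha f$, $0\leq|\alpha|\leq m-1$, to multiples of $\zeta$. There are at most $(C/\zeta)^{Ch^{-k}}$ possible outcomes. We put in $\mathcal N$ one map for each outcome which occurs. By \eqref{taylor}, two maps $f,f'$ with the same outcome are at $C^1$ distance at most $C\zeta$. Hence $|f-f'|+|J_f-J_{f'}|\leq C\zeta$, and $ii)$ follows.
\end{proof}

We will use the Chernoff bound in the following form.

\begin{lem}\label{chernoff}
Let $S$ be a finite sum of independent random variables with values in $[0,b]$. For $0<\alpha\leq1$ and $t>0$,
$$
\mathbb P\left(S>(1+\alpha)\,\mathbb ES+\frac{tb}{\alpha}\right)\leq e^{-t}.
$$
\end{lem}

\begin{proof}
For $0\leq y\leq b$, convexity gives $e^{\alpha y/b}\leq1+(e^\alpha-1)y/b\leq1+\alpha(1+\alpha)y/b$. By independence, $\mathbb E\,e^{\alpha S/b}\leq\exp(\alpha(1+\alpha)\mathbb ES/b)$. We conclude by Markov's inequality.
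\end{proof}

\section{Spreading of a conformal factor by pinching maps}\label{spread}

The aim of this section is to replace an arbitrary conformal factor by one whose integrals over small balls decay at a definite rate.

\begin{prop}\label{morrey}
There exist $\beta=\beta(n)\in(0,1)$ and $C>0$ with the following property. For every continuous $\rho\geq0$ on $M$ with $\int_M\rho^n=1$ there is $H\in\mathcal D$ such that
\begin{equation}\label{morrey_ineq}
\int_{B(y,r)}(H^\#\rho)^k\leq Cr^{n-k+\beta}
\end{equation}
for all $y\in M$, $r>0$ and $2\leq k\leq n-1$.
\end{prop}

The map $H$ is assembled from copies of a Euclidean model, which takes an annulus of fixed modulus onto an annulus of arbitrarily large modulus. We set $c_0=e^{-7}$.

\begin{lem}\label{neck}
There exists $K_0=K_0(n)\geq1$ with the following property. For every $0<\sigma\leq1$ and every continuous $\rho\geq0$ on the closed unit ball of $\R^n$ there is a smooth map $N:\R^n\to\R^n$ such that:
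\begin{enumerate}[i)]
\item $N$ is a $C^1$ limit of diffeomorphisms which are isotopic to the identity through diffeomorphisms supported in $\{|x|\leq e^{-1}\}$;
\item $N(x)=\sigma x$ for $|x|\leq c_0$, and $|dN|\leq K_0$ everywhere;
\item $\displaystyle\int_{\{c_0<|x|<1\}}(N^\#\rho)^n\leq K_0\int_{\{\sigma c_0<|x|<1\}}\rho^n$.
\end{enumerate}
\end{lem}

\begin{proof}
We fix three smooth functions, independent of $\sigma$ and $\rho$. The first, $u:\R\to[0,1]$, is supported in $[1,7]$ and equals $1$ on $[2,6]$. The second, $\chi:\R\to[0,1]$, is supported in $[2,6]$ and satisfies $\chi(4)=1$ and $|\chi'|\leq1$. The third, $\psi:[0,\infty)\to[0,\pi]$, is non-decreasing, with $\psi(s)=s$ near $0$ and $\psi=\pi$ on $[\pi/2,\infty)$.

\smallskip\noindent{\bf Step 1 (definition of the map).} For $0\leq a<1$ let
$$
\lambda(t)=\frac1{1-a\chi(t)},\qquad\tau(t)=\int_0^t\lambda .
$$
Then $\lambda\geq1$ and $|\lambda'|\leq\lambda^2$. Integrating $(\log\lambda)'\leq\lambda$, we obtain
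\begin{equation}\label{lambda}
\lambda(t)\leq e^{\tau(t)}\qquad\text{for }t\geq0 .
\end{equation}
We have $\tau(t)=t$ for $t\leq2$ and $\tau(t)=t+L(a)$ for $t\geq6$, where $L$ is continuous and $L(0)=0$. Since $1-\chi(t)\leq|t-4|$, we also have $L(a)\to\infty$ as $a\to1$.

Write a point of $\R^n\setminus\{0\}$ as $x=e^{-t}(\cos\phi,\omega\sin\phi)$, with $\phi\in[0,\pi]$ and $\omega\in S^{n-2}$. For $0\leq b\leq1$ define $N_{a,b}(0)=0$ and
$$
N_{a,b}:(t,\phi,\omega)\longmapsto(\tau(t),F(t,\phi),\omega),\qquad F=(1-bu(t))\,\phi+bu(t)\,\psi(\lambda(t)\phi).
$$
Near $\phi=0$ we have $F=(1-bu+bu\lambda)\phi$, and near $\phi=\pi$ we have $\pi-F=(1-bu)(\pi-\phi)$. In normal coordinates at the poles of $S^{n-1}$ these are multiplications by scalars. Moreover $N_{a,b}(x)=x$ for $|x|\geq e^{-1}$, and $N_{a,b}(x)=e^{-L(a)}x$ for $|x|\leq c_0$. Hence $N_{a,b}(x)$ is smooth in $(a,b,x)$. If $b<1$, then $\partial_\phi F\geq1-b>0$, and $N_{a,b}$ is a diffeomorphism. Finally, $N_{0,0}$ is the identity.

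We choose $a$ so that $e^{-L(a)}=\sigma$ and put $N_1=N_{a,1}$. This map satisfies $i)$ and the first part of $ii)$.

\smallskip\noindent{\bf Step 2 (the differential).} Let $b=1$ and $0\leq t\leq7$. Clearly $|\partial_\phi F|\leq C_n\lambda$. Since $F(t,0)=0$ and $F(t,\pi)=\pi$, it follows that $\sin F\leq C_n\lambda\sin\phi$. Where $\psi'(\lambda\phi)\neq0$ we have $\lambda\phi\leq\pi/2$, hence $|\lambda'|\phi\leq\pi\lambda/2$. This gives $|\partial_tF|\leq C_n\lambda$. Thus the differential of $N_1$ has norm at most $C_n\lambda$ in the product metric of $\R\times S^{n-1}$. In the Euclidean metric this reads
\begin{equation}\label{dN}
\dil N_1\leq|dN_1|\leq C_ne^{t-\tau}\lambda .
\end{equation}
Together with \eqref{lambda}, this proves $ii)$.

On the open set where $\lambda(t)>1$ and $\lambda(t)\phi>\pi/2$ we have $F=\pi$. There $N_1$ takes values in a half-line, so $\dil N_1=0$. Consequently, for each $t$, the function $\dil N_1$ vanishes outside a subset of $S^{n-1}$ of measure at most $C_n\lambda(t)^{1-n}$. (This is trivial if $\lambda(t)=1$.)

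\smallskip\noindent{\bf Step 3 (choice of the axis).} For $O\in SO(n)$ the map $N_O=O\circ N_1\circ O^{-1}$ still satisfies $i)$ and $ii)$. Let $A(r)$ be the mean value of $\rho^n$ on $\{|x|=r\}$. We average with respect to the Haar probability measure. By Step 2, and since $\tau'=\lambda$,
\begin{align*}
\int_{SO(n)}\int_{\{c_0<|x|<1\}}(N_O^\#\rho)^n\,dx\,dO&=\int_{\{c_0<|x|<1\}}A(|N_1|)(\dil N_1)^n\,dx\\
&\leq C_n\int_0^7A(e^{-\tau})\,(e^{t-\tau}\lambda)^n\,\lambda^{1-n}e^{-nt}\,dt\\
&=C_n\int_0^{7+L(a)}A(e^{-\tau})\,e^{-n\tau}\,d\tau .
\end{align*}
The last integral is a dimensional multiple of $\int_{\{\sigma c_0<|x|<1\}}\rho^n$. Hence $iii)$ holds with $N=N_O$ for some $O$.
\end{proof}

We now fix the dimensional constants
\begin{equation}\label{constants}
K=2K_0,\qquad\eta=\frac1{4K},\qquad\theta=1-\eta,\qquad\kappa=(1+\eta)^{\frac1{4n}},\qquad\Lambda=\frac{32K}{c_0}.
\end{equation}
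Note that $\eta\leq1/8$. We also fix $r_0>0$, smaller than the injectivity radius of $g_0$, such that for every $x\in M$ the singular values of $d\exp_x$ lie in $[\kappa^{-1},\kappa]$ on the ball of radius $r_0$.

\begin{lem}\label{neck_M}
Let $x\in M$, $0<R\leq r_0$, $0<\sigma\leq1$, and let $\rho\geq0$ be continuous on $M$. There is $T\in\mathcal D$, equal to the identity outside a compact subset of $B(x,R)$ and mapping $B(x,R)$ to itself, such that $|dT|\leq K$ and:
\begin{enumerate}[i)]
\item on $B(x,c_0R)$, the map $T$ multiplies the distance from $x$ by $\sigma$, and $|dT|\leq\kappa^2\sigma$;
\item $\int_E(T^\#\rho)^n\leq(1+\eta)\int_{T(E)}\rho^n$ for every Borel set $E\subset B(x,c_0R)$;
\item for $0\leq r\leq c_0R$,
$$
\int_{B(x,R)\setminus B(x,r)}(T^\#\rho)^n\leq K\int_{B(x,R)\setminus B(x,\sigma r)}\rho^n .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Identify $T_xM$ with $\R^n$, and let $\Psi(v)=\exp_x(Rv)$ for $|v|\leq1$. Apply Lemma \ref{neck} to $\rho\circ\Psi$, and extend $T=\Psi\circ N\circ\Psi^{-1}$ by the identity. Conjugation by $\Psi$ increases $|dN|$ and $\dil N$ by a factor of at most $\kappa^2$, and the Jacobian of $\Psi$ lies between $(R/\kappa)^n$ and $(R\kappa)^n$. An integral inequality of the form $ii)$ or $iii)$ for $N$ therefore passes to $T$ with an additional factor $\kappa^{4n}=1+\eta\leq2$. On $\{|v|\leq c_0\}$ the map $N$ is a homothety, which gives $i)$ and $ii)$. Statement $iii)$ follows from $ii)$ and Lemma \ref{neck} $iii)$.
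\end{proof}

\begin{proof}[Proof of Proposition \ref{morrey}]
Let $r_j=r_0\Lambda^{-j}$ and $\rho_0=\rho$. We construct maps $H_j\in\mathcal D$ and functions $\rho_{j+1}=H_j^\#\rho_j$ such that the measures $\mu_j=\rho_j^n\,dv_{g_0}$ satisfy
\begin{equation}\label{invariant}
\mu_j(B(y,r_j))\leq\theta^j\qquad\text{for all }y\in M .
\end{equation}
For $j=0$ this holds because $\mu_0(M)=1$.

\smallskip\noindent{\bf Step 1 (from one scale to the next).} Assume \eqref{invariant} for some $j$. We call a ball $B(x,s)$ {\it heavy} if $s\leq r_{j+1}$ and $\mu_j(B(x,s))\geq(1-2\eta)\theta^j$. Since $1-2\eta\geq3/4$, a ball of radius $r_j$ cannot contain two disjoint heavy balls. Hence the distance between the centers of two heavy balls is either less than $2r_{j+1}$ or greater than $r_j/2$. As $4r_{j+1}\leq r_j/2$, the first alternative is an equivalence relation, and it has finitely many classes. The function $(x,s)\mapsto\mu_j(B(x,s))$ is continuous on $M\times[0,r_{j+1}]$ and vanishes for $s=0$. So each class contains a ball $B(x_\ell,s_\ell)$ of least radius, and $s_\ell>0$.

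The balls $B(x_\ell,r_j/4)$ are pairwise disjoint. For each $\ell$ we apply Lemma \ref{neck_M} to $\rho_j$, with
$$
x=x_\ell,\qquad R=\frac{r_j}8,\qquad\sigma=\frac{s_\ell}{2r_{j+1}},
$$
and we let $H_j$ be the composition of the resulting maps. If there are no heavy balls, $H_j$ is the identity. Let $\mathcal B_j$ be the family of the balls $B(x_\ell,r_j/8)$. Outside their union, $\rho_{j+1}=\rho_j$. By Lemma \ref{neck_M} $iii)$ with $r=0$,
\begin{equation}\label{increase}
\mu_{j+1}(B')\leq K\mu_j(B')\qquad\text{for all }B'\in\mathcal B_j .
\end{equation}
We note that $c_0R\geq4r_{j+1}$ by \eqref{constants}. Let $B=B(y,r_{j+1})$. To prove that $\mu_{j+1}(B)\leq\theta^{j+1}$ we distinguish three cases.

\begin{enumerate}[a)]
\item $B$ meets no ball of $\mathcal B_j$. Then $B$ is not heavy, and $\mu_{j+1}(B)=\mu_j(B)<(1-2\eta)\theta^j\leq\theta^{j+1}$.

\item $B$ meets $B(x_\ell,2r_{j+1})$ for some $\ell$. Then $B\subset B(x_\ell,c_0R)$. By Lemma \ref{neck_M} $i)$, the set $H_j(B)$ lies in the ball with center $H_j(y)$ and radius $\kappa^2s_\ell/2<s_\ell$, and the distance from $H_j(y)$ to $x_\ell$ is less than $3s_\ell/2<2r_{j+1}$. By the minimality of $s_\ell$ this ball is not heavy. Lemma \ref{neck_M} $ii)$ gives
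$$
\mu_{j+1}(B)\leq(1+\eta)(1-2\eta)\theta^j\leq\theta^{j+1}.
$$

\item $B$ meets $B(x_\ell,r_j/8)$ but not $B(x_\ell,2r_{j+1})$. Then $B\subset B(x_\ell,r_j/4)\setminus B(x_\ell,2r_{j+1})$. Lemma \ref{neck_M} $iii)$ with $r=2r_{j+1}$, together with \eqref{invariant}, gives
$$
\mu_{j+1}(B)\leq K\mu_j\big(B(x_\ell,r_j/4)\setminus B(x_\ell,s_\ell)\big)\leq2K\eta\,\theta^j=\frac{\theta^j}2\leq\theta^{j+1}.
$$
\end{enumerate}
This proves \eqref{invariant} for $j+1$.

\smallskip\noindent{\bf Step 2 (the process stops).} Since $|dH_j|\leq K$, we have $\sup\rho_j\leq K^j\sup\rho$. The $\mu_j$-measure of a ball of radius $r_{j+1}$ is therefore at most $C(K/\Lambda)^{nj}(\sup\rho)^n$, which is $o(\theta^j)$ as $j\to\infty$. So there is $J\geq1$ such that $\mathcal B_j$ is empty for all $j\geq J$. We set
$$
H=H_0\circ H_1\circ\dots\circ H_{J-1}\in\mathcal D .
$$
By \eqref{chain}, $H^\#\rho\leq\rho_J$.

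\smallskip\noindent{\bf Step 3 (the effect of the smaller scales).} Fix $y\in M$ and $i\geq0$. Let $B=B(y,r_i/2)$, and let $E_j=B(y,(r_i+r_j)/2)$ for $j\geq i$. A ball of $\mathcal B_j$ which meets $E_{j+1}$ is contained in $E_j$. By \eqref{increase} it follows that $\mu_{j+1}(E_{j+1})\leq K\mu_j(E_j)$. Since $\mu_i(E_i)\leq\theta^i$, we obtain
$$
\mu_j(E_j)\leq K^{j-i}\theta^i .
$$
The balls of $\mathcal B_j$ which meet $B$ are disjoint, they lie in $E_j$, and each has $\mu_j$-measure at least $\frac34\theta^j$. Hence there are at most $2(2K)^{j-i}$ of them. For each such ball $B'$, H\"older's inequality, \eqref{increase} and \eqref{invariant} give
$$
\int_{B'}\rho_{j+1}^{n-1}\leq\mu_{j+1}(B')^{\frac{n-1}n}|B'|_{g_0}^{\frac1n}\leq C_n\,\theta^{\frac{j(n-1)}n}r_j .
$$
In the same way $\int_B\rho_i^{n-1}\leq C_n\theta^{i(n-1)/n}r_i$.

At each point of $B$, either $\rho_J=\rho_i$, or $\rho_J=\rho_{j+1}$ where $j\geq i$ is the last index for which the point lies in a ball of $\mathcal B_j$. Since $2K/\Lambda\leq1/2$, we conclude that
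$$
\int_B\rho_J^{n-1}\leq C_n\sum_{j\geq i}(2K)^{j-i}\theta^{\frac{j(n-1)}n}r_j\leq C_n\,\theta^{\frac{i(n-1)}n}r_i .
$$
Define $\beta\in(0,1)$ by $\theta=\Lambda^{-n\beta}$, so that $\theta^{i/n}=(r_i/r_0)^\beta$. Given $r\leq r_0/2$, we choose $i$ with $r_{i+1}<2r\leq r_i$ and find
$$
\int_{B(y,r)}\rho_J^{n-1}\leq Cr^{1+(n-1)\beta}.
$$
By H\"older's inequality, $\int_{B(y,r)}\rho_J^k\leq Cr^{n-k+k\beta}\leq Cr^{n-k+\beta}$ for $2\leq k\leq n-1$. Covering $M$ by balls of radius $r_0/2$ we get $\int_M\rho_J^k\leq C$, which gives \eqref{morrey_ineq} also for $r>r_0/2$.
\end{proof}

\section{Random perturbations of the identity}\label{random}

Estimate \eqref{morrey_ineq} controls integrals over balls, but not over sets of dimension $k$. We show here that the latter are controlled after a perturbation which is small in $C^1$.

\begin{prop}\label{trace}
Let $0<\beta<1$, $0<\varepsilon\leq1$, and let $m\geq1+8n^2/\beta$ be an integer. There exists $C>0$ with the following property. Let $h_2,\dots,h_{n-1}$ be non-negative continuous functions on $\R^q$ such that
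\begin{equation}\label{hyp}
\int_Bh_k\leq r^{q-k+\beta}
\end{equation}
for every ball $B\subset\R^q$ of radius $r\leq1$. Then there is $V\in C^1(\R^q,\R^q)$, with $\sup|V|+\sup|dV|\leq\varepsilon$, such that
\begin{equation}\label{trace_ineq}
\int h_k(x+V(x))\,d\nu_f(x)\leq C
\end{equation}
for all $2\leq k\leq n-1$ and all $f\in\mathcal S_k$.
\end{prop}

\begin{proof}
Fix a smooth function $\varphi:\R^q\to[0,1]$, compactly supported in $(-1,1)^q$ and equal to $1$ on $[-2/3,2/3]^q$. Fix also a smooth probability density $p$ supported in the unit ball of $\R^q$. Let $\xi_{j,z}$, for $j\geq0$ and $z\in\mathbb Z^q$, be independent random vectors in the unit ball with density $p$. We define
$$
V(x)=\sum_{j\geq0}\delta_j\sum_{z\in\mathbb Z^q}\varphi(2^jx-z)\,\xi_{j,z},\qquad\delta_j=\frac{c\,\varepsilon}{(j+1)^2\,2^j}.
$$
The $j$-th term has $C^1$ norm at most a constant times $2^j\delta_j$. Hence the series converges in $C^1$. We choose $c\in(0,1]$, depending only on $q$ and $\varphi$, so that $\sup|V|+\sup|dV|\leq\varepsilon$ for every outcome.

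\smallskip\noindent{\bf Step 1 (conditional expectations).} Fix $k$. Let $w_j(x)$ be obtained from $h_k(x+V(x))$ by integrating over all the variables $\xi_{i,z}$ with $i\geq j$. It is a function of $x$ and of the variables with $i<j$. We claim that, for all values of these variables,
\begin{equation}\label{wj}
0\leq w_j\leq C\,2^{j(k-\frac{3\beta}4)},\qquad\Lip w_j\leq C\,2^{j(k+1)} .
\end{equation}
Indeed, every point has a ball around it on which $\varphi(2^jx-z)=1$ for a suitable $z$. On this ball $x+V(x)=Z(x)+\delta_j\xi_{j,z}$, where $Z$ is $2$-Lipschitz and does not depend on $\xi_{j,z}$. Integration over $\xi_{j,z}$ alone gives $\tilde h(Z(x))$, where
$$
\tilde h(y)=\delta_j^{-q}\int_{\R^q}h_k(v)\,p\Big(\frac{v-y}{\delta_j}\Big)\,dv .
$$
By \eqref{hyp}, $\tilde h\leq C\delta_j^{\beta-k}$ and $|\nabla\tilde h|\leq C\delta_j^{\beta-k-1}$. Integrating over the remaining variables, and bounding powers of $j+1$ by $C2^{j\beta/4}$, we obtain \eqref{wj}.

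The variables with $i\geq j$ affect $V$ by at most $C2^{-j}$, and $h_k$ is continuous. Hence, for every outcome and every $x$,
\begin{equation}\label{limit}
\lim_{j\to\infty}w_j(x)=h_k(x+V(x)).
\end{equation}
For $f\in\mathcal S_k$ we set $X_j(f)=\int w_j\,d\nu_f$. By \eqref{wj}, $X_0(f)\leq C$.

\smallskip\noindent{\bf Step 2 (one patch and one scale).} Fix $f\in\mathcal S_k$ and $j\geq0$, and condition on the variables $\xi_{i,z}$ with $i<j$. By Fubini's theorem the conditional expectation of $X_{j+1}(f)$ is $X_j(f)$. For $z\in\mathbb Z^q$ let $P_z=2^{-j}(z+[0,1)^q)$, and write
$$
X_{j+1}(f)=\sum_zY_z,\qquad Y_z=\int_{P_z}w_{j+1}\,d\nu_f .
$$
Only finitely many cubes $P_z$ meet $M$. Since $k^2/(m-1)\leq\beta/4$, Lemma \ref{patches} $i)$ and \eqref{wj} give
$$
0\leq Y_z\leq b_j:=C\,2^{-\frac{j\beta}2}.
$$
Under our conditioning, $Y_z$ depends only on the $\xi_{j,z'}$ with $z'\in z+\{0,1\}^q$. So the variables $Y_z$ with $z$ in a given class modulo $2\mathbb Z^q$ are independent. We apply Lemma \ref{chernoff} to each of the $2^q$ classes, with
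$$
\alpha_j=2^{-\frac{j\beta}8},\qquad t_j=A\,2^{\frac{j\beta}4},
$$
where $A\geq1$ will be chosen below. As $t_jb_j/\alpha_j=CA\alpha_j$, the inequality
\begin{equation}\label{one_step}
X_{j+1}(f)\leq(1+\alpha_j)X_j(f)+CA\alpha_j
\end{equation}
fails with probability at most $2^qe^{-t_j}$.

\smallskip\noindent{\bf Step 3 (all patches and all scales).} Let $\mathcal N_{k,j}\subset\mathcal S_k$ be the set given by Lemma \ref{patches} $ii)$ with $\zeta=2^{-j(k+2)}$. Since $k(k+2)/(m-1)\leq\beta/8$,
$$
\log\#\mathcal N_{k,j}\leq C(j+1)2^{\frac{j\beta}8}\leq C\,2^{\frac{j\beta}4}.
$$
We can therefore fix $A$, independently of the functions $h_k$, so that
$$
\sum_{k=2}^{n-1}\sum_{j\geq0}2^q\,\#\mathcal N_{k,j}\,e^{-t_j}<1 .
$$
Then there is an outcome for which \eqref{one_step} holds for all $k$, all $j$ and all $f\in\mathcal N_{k,j}$. We fix such an outcome.

Let now $f\in\mathcal S_k$ be arbitrary. By Lemma \ref{patches} $ii)$ and \eqref{wj}, for each $j$ there is $f'\in\mathcal N_{k,j}$ with
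$$
|X_j(f)-X_j(f')|+|X_{j+1}(f)-X_{j+1}(f')|\leq C2^{-j}\leq C\alpha_j .
$$
Hence $X_{j+1}(f)\leq(1+\alpha_j)X_j(f)+C\alpha_j$ for all $j$, and by induction
$$
X_j(f)\leq\Big(X_0(f)+C\sum_{i\geq0}\alpha_i\Big)\prod_{i\geq0}(1+\alpha_i)\leq C .
$$
Inequality \eqref{trace_ineq} follows from \eqref{limit} and Fatou's lemma.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main_2}}\label{proofs}

We begin with the general statement.

\begin{proof}[Proof of Theorem \ref{main_2}]
Let $\beta=\beta(n)$ be given by Proposition \ref{morrey}, and let $m=1+\lceil8n^2/\beta\rceil$. Write $g=\rho^2g_0$. By scaling we may assume that $|M|_g=\int_M\rho^n=1$.

It suffices to find $\Phi\in\Diff_0(M)$ such that
\begin{equation}\label{goal}
|\Phi\circ f|_g\leq C\qquad\text{for all }f\in\mathcal S_k,\quad2\leq k\leq n-1 .
\end{equation}
Indeed, given any $f\in C^m(Q^k,M)$, let $d$ be the integer part of $1+\|f\|_m$ and divide $Q^k$ into $d^k$ equal cubes. After rescaling to $Q^k$, the restriction of $f$ to each of them belongs to $\mathcal S_k$. Summing \eqref{goal} over these restrictions gives \eqref{main_ineq_2}.

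\smallskip\noindent{\bf Step 1 (extension to $\R^q$).} Let $H\in\mathcal D$ be given by Proposition \ref{morrey}. Fix $\varepsilon_0\in(0,1]$ such that the closed $4\varepsilon_0$-neighborhood of $M$ lies in a tubular neighborhood, and let $\Pi$ be the nearest point projection to $M$. Fix a continuous function $\vartheta:\R^q\to[0,1]$ which equals $1$ within distance $\varepsilon_0$ of $M$ and vanishes at distance at least $2\varepsilon_0$. Let
$$
\hat h_k=\vartheta\cdot\big((H^\#\rho)\circ\Pi\big)^k,
$$
extended by zero. Let $B\subset\R^q$ be a ball of radius $r\leq\varepsilon_0$ which meets the support of $\vartheta$. Then $\Pi(B)$ lies in a ball of $M$ of radius $Cr$, and each normal fiber meets $B$ in a set of $(q-n)$-dimensional measure at most $Cr^{q-n}$. Integrating in tubular coordinates and using \eqref{morrey_ineq}, we get
$$
\int_B\hat h_k\leq C_1r^{q-k+\beta},
$$
with $C_1$ independent of $g$. Since $\int_{\R^q}\hat h_k\leq C$, the same holds for all $r\leq1$ after enlarging $C_1$. Thus the functions $h_k=\hat h_k/C_1$ satisfy \eqref{hyp}.

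\smallskip\noindent{\bf Step 2 (the perturbation).} Diffeomorphisms form an open set in the $C^1$ topology. We can therefore fix $\varepsilon\in(0,\varepsilon_0]$, independent of $g$, such that for every smooth $V$ with $\sup|V|+\sup|dV|\leq\varepsilon$ the map
$$
G_V:M\to M,\qquad G_V(x)=\Pi(x+V(x)),
$$
is a diffeomorphism with $|dG_V|\leq2$. It is isotopic to the identity through the maps $G_{tV}$, $0\leq t\leq1$.

Let $V$ be given by Proposition \ref{trace} for this $\varepsilon$, and let $G=G_V$. By mollifying $V$ we see that $G\in\mathcal D$ and $|dG|\leq2$. For $f\in\mathcal S_k$, inequality \eqref{volume} applied to $G\circ f$, together with \eqref{trace_ineq}, gives
\begin{equation}\label{almost}
|H\circ G\circ f|_g\leq2^k\int\big((H^\#\rho)\circ G\big)^k\,d\nu_f=2^kC_1\int h_k(x+V(x))\,d\nu_f(x)\leq C .
\end{equation}

\smallskip\noindent{\bf Step 3 (approximation).} Since $H\circ G\in\mathcal D$, there are $\Phi_i\in\Diff_0(M)$ converging to $H\circ G$ in $C^1$. The tensors $\Phi_i^*g$ converge uniformly to $(H\circ G)^*g$. The maps in $\mathcal S_k$ have uniformly bounded differentials, and $\sqrt{\det}$ is uniformly continuous on bounded sets of non-negative symmetric matrices. Hence $|\Phi_i\circ f|_g\to|H\circ G\circ f|_g$ uniformly in $f\in\mathcal S_k$. By \eqref{almost}, inequality \eqref{goal} holds with $\Phi=\Phi_i$ for $i$ large enough.
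\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Cover $\Sigma$ by the images of finitely many smooth embeddings $e_1,\dots,e_d:Q^k\to\Sigma$. The quantities $\|F\circ e_i\|_m$ are bounded uniformly in $F\in\mathcal F$, and $|\Phi\circ F|_g\leq\sum_i|\Phi\circ F\circ e_i|_g$. The claim follows from \eqref{main_ineq_2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The maps $F_t:S^2\to S^3$, $F_t(x)=(\sqrt{1-t^2}\,x,t)$, parametrize the slices $\Sigma_t$, and they form a bounded subset of $C^m(S^2,S^3)$ for every $m$. By Corollary \ref{cor1}, for each $g\in[g_0]$ there is $\Phi\in\Diff_0(S^3)$ with $|\Phi(\Sigma_t)|_g\leq C|S^3|_g^{2/3}$ for all $t$. Taking $\Phi_t=\Phi$ in \eqref{width} we obtain \eqref{main_ineq}. The last assertion follows from the theorem of Simon and Smith recalled after \eqref{width}.
\end{proof}

\begin{rem}\label{curves}
Fix $x_0\in M$ and consider the metrics $g_\delta=(|x-x_0|^2+\delta^2)^{-1}g_0$. As $\delta\to0$, the volume of $M$, its diameter, and the volume of a fixed embedded $k$-dimensional disc centered at $x_0$ are all of order $\log(1/\delta)$. Hence \eqref{main_ineq_2} fails if $\Phi$ is required to be the identity. It also fails for $k=1$, however $\Phi$ is chosen. Indeed, any two points of $M$ are joined by a $g_0$-geodesic $f$ with $\|f\|_m\leq C$, so the case $k=1$ would bound the diameter of $(M,g_\delta)$ by $C|M|_{g_\delta}^{1/n}$.
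\end{rem}

\appendix
\section{Minimal two-spheres and Morse functions}\label{appendix}

Here we combine Theorem \ref{main_2} with two classical results in order to prove Corollaries \ref{cor2} and \ref{cor3}.

Let $l\geq2$ and let $D$ be the closed unit ball of $\R^{l-2}$ (a point with empty boundary if $l=2$). Consider a continuous map $t\mapsto u_t$ from $D$ to $C^1(S^2,M)$ such that $u_t$ is a constant map for every $t\in\partial D$. It induces a map
$$
S^l\to M,\qquad(t,\sqrt{1-|t|^2}\,x)\mapsto u_t(x).
$$
We call the family {\it essential} if this map is not null-homotopic. Let $E(u)=\frac12\int_{S^2}|du|^2$ be the energy, computed with the round metric $\gamma$ on $S^2$ and with $g$ on $M$. The min-max argument of Sacks and Uhlenbeck yields the following statement (see the proof of \cite[Theorem 5.7]{su}, and also \cite{mm,cm}).

\begin{thm}[Sacks--Uhlenbeck]\label{su}
If $(u_t)$ is an essential family, there is a non-constant harmonic map $u:S^2\to(M,g)$ with $E(u)\leq\max_tE(u_t)$. The map $u$ is a conformal branched minimal immersion, and its area equals $E(u)$.
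\end{thm}

We pass from area to energy by a conformal reparametrization, as in \cite{cm}.

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix a smooth map $U:S^l\to M$ which is not null-homotopic, and let $F_t(x)=U(t,\sqrt{1-|t|^2}\,x)$. This family is essential and bounded in $C^m(S^2,M)$. Let $g\in[g_0]$, normalized so that $|M|_g=1$. By Corollary \ref{cor1}, the essential family $u_t=\Phi\circ F_t$ satisfies $|u_t|_g\leq C$.

For $\delta>0$ small enough, all the metrics $\gamma_t=u_t^*g+\delta\gamma$ have area at most $C+1$. Let $\psi_t:(S^2,\gamma)\to(S^2,\gamma_t)$ be the orientation preserving conformal diffeomorphism which fixes three given points. This diffeomorphism depends continuously on the target metric in the $C^\infty$ topology \cite{ab,ee}. Deforming $\gamma_t$ linearly to $\gamma$, we see that the family $(u_t\circ\psi_t)$ is essential. By the conformal invariance of the energy,
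$$
E(u_t\circ\psi_t)=\frac12\int_{S^2}\operatorname{tr}_{\gamma_t}(u_t^*g)\,dv_{\gamma_t}\leq|S^2|_{\gamma_t}\leq C+1 .
$$
We conclude by Theorem \ref{su}.
\end{proof}

For level sets we use the algebraic lemma of Yomdin and Gromov \cite{yomdin,gromov} (see also \cite{bn}).

\begin{thm}[Yomdin--Gromov]\label{yg}
Let $r\geq1$, and let $X\subset[0,1]^n$ be a semi-algebraic set of dimension $k$, defined by polynomials whose degrees add up to at most $d$. Then $X$ is covered by the images of at most $C(n,d,r)$ maps $(0,1)^k\to X$ of class $C^r$ whose partial derivatives of orders $1,\dots,r$ are bounded by $1$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor3}]
By the Morse lemma and the implicit function theorem, $M$ is covered by the images of finitely many smooth embeddings $e_i:[0,1]^n\to M$ such that each $v\circ e_i$ is a non-constant polynomial of degree at most $2$. The level sets of these polynomials have dimension at most $n-1$, and those of lower dimension can be ignored. We apply Theorem \ref{yg} to the others with $r=m+1$, so that the resulting maps extend to $C^m$ maps on $Q^{n-1}$.

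It follows that each level set $v^{-1}(t)$ is covered, up to a set of lower dimension, by the images of at most $C$ maps $f\in C^m(Q^{n-1},M)$ with $\|f\|_m\leq C$, where $C$ now depends also on $v$ but not on $t$. The corresponding level set of $v\circ\Phi^{-1}$ is $\Phi(v^{-1}(t))$. Its volume is bounded by summing \eqref{main_ineq_2} over these maps.
\end{proof}

\end{document}
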